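\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sm}{\smallsetminus}

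\begin{document}

\title{Zariski's existence problem via periodic tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether an irreducible complex plane curve is the branch curve of a non-cyclic finite covering of the plane. In particular, the order of the smallest nonabelian finite quotient of the fundamental group of the complement has no computable bound in terms of the degree. The proof encodes periodic tilings in discriminants of families of curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
This paper concerns the finite coverings of the complex projective plane ramified along a given irreducible curve~$B$. The Galois coverings correspond to the finite quotients of $\pi_1(\PP^2\sm B)$. The abelianization of this group is cyclic of order $\deg B$, and it accounts for the coverings obtained by extracting a root of the equation of~$B$. The existence problem, studied by O.~Zariski~\cite{Z1} in 1929, asks whether there are any others. It is the problem for which these groups were introduced.

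The answer is negative for nodal curves (W.~Fulton~\cite{Fu}, P.~Deligne~\cite{De}) and for curves with sufficiently few singularities (M.~Nori~\cite{No}). It is positive for Zariski's sextic with six cusps on a conic. In general, the Zariski--van Kampen method~\cite{vK} gives a presentation of the group, and one has to search for its finite quotients. The outcome is hard to foresee even in degree six. For example, A.~Degtyarev~\cite{Dg} found that the group of the sextic with singularities $\mathbf E_7\oplus2\mathbf A_4\oplus2\mathbf A_2$ has commutant $\SL(2,\F_{19})$. This curve has non-cyclic coverings, but none of them is solvable, so the Alexander invariants do not see them. One would like to have a criterion valid in all degrees, or at least a bound telling how far to search. We show that neither can be given algorithmically.

For abstract finitely presented groups, the existence of a nontrivial finite quotient is undecidable by a theorem of M.~Bridson and H.~Wilton~\cite{BW}. This does not apply to curves, because fundamental groups of smooth varieties are subject to strong restrictions and cannot be prescribed by a presentation; see~\cite{Ar}. Related phenomena are known in neighboring settings. D.~Toledo~\cite{To} constructed projective varieties whose groups are not residually finite, W.~Hu and P.~Wu~\cite{HW} projective surfaces with infinite fundamental group and no finite coverings, and A.~Suciu~\cite{Su} Hurwitz curves with non-Hopfian groups.

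\subsection{Principal results}
A curve is given by its equation, with coefficients in $\Qbar\subset\C$.

\begin{theorem}\label{th.main}
There is no algorithm which, given an irreducible curve $B\subset\PP^2$, decides whether the group $\pi_1(\PP^2\sm B)$ has a non-cyclic finite quotient.
\end{theorem}

A \emph{tile set} is a nonempty finite set~$T$ with two binary relations, telling which tile may be placed to the right of, respectively above, which. A \emph{tiling} is a map $\Z^2\to T$ respecting these rules. It is \emph{periodic} if it is invariant under $n\Z^2$ for some $n>0$. By a theorem of Yu.~Gurevich and I.~Koryakov~\cite{GK}, no algorithm decides whether a tile set admits a periodic tiling. Hence, Theorem~\ref{th.main} follows from the next statement.

\begin{theorem}\label{th.tiles}
There is an algorithm assigning to each tile set~$T$ an irreducible curve $B_T\subset\PP^2$ over~$\Qbar$ with the following properties:
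\begin{enumerate}
\item if $T$ admits no periodic tiling, then all finite quotients of $\pi_1(\PP^2\sm B_T)$ are cyclic;
\item if $T$ admits a periodic tiling, then $\pi_1(\PP^2\sm B_T)$ has a non-solvable finite quotient.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.bound}
For each computable function $\psi\colon\mathbb N\to\mathbb N$, there is an irreducible curve~$B$ such that $\pi_1(\PP^2\sm B)$ has non-cyclic finite quotients, all of them of order greater than $\psi(\deg B)$.
\end{corollary}

\begin{corollary}\label{cor.other}
For irreducible curves~$B$, it is undecidable whether all algebraic functions on~$\PP^2$ ramified only along~$B$ are expressible in radicals. It is also undecidable whether $\pi_1(\PP^2\sm B)$ has a finite dimensional linear representation with nonabelian image.
\end{corollary}

Theorem~\ref{th.tiles} and both corollaries are proved in~\ref{s.proof}.

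\begin{remark}
The curves $B_T$ have large degree, and we have no control over their singularities. The theorem says nothing about the restricted problem for curves with simple singularities, nor about the conjecture in~\cite{Dg} that an irreducible sextic not of torus type has a finite group.
\end{remark}

\subsection{Tools and further results}
We work with representations of the fundamental group of a variety that satisfy equations of the form
\[
1+g+\dots+g^{m-1}=0,
\]
where $g$ is a small loop at infinity. Such an equation forbids an eigenvalue, so it can express the rules of a tiling. An arrangement of eight divisors in a product of elliptic curves is enough for this purpose.

The principal tool is Proposition~\ref{p.module}, which converts these linear equations into relations in a group. Consider a curve in the variety and a function on it with two double zeros. Once a few loops at infinity are killed, the collision of the double zeros normally generates an \emph{abelian} subgroup. Moving one zero along the curve makes this subgroup a solution of the given equations. We use the construction twice. The second time, it is placed inside the complement of an irreducible discriminant. The result, Proposition~\ref{p.curve}, does not involve tilings: it turns any system of such equations into an irreducible plane curve.

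Several ingredients have earlier sources. Plane sections of discriminants were studied by Zariski and by I.~Dolgachev and A.~Libgober~\cite{DL}. Killing powers of Dehn twists by degenerating curves is an idea of F.~Bogomolov and L.~Katzarkov~\cite{BK}. The squares of the twists about three and five points are the generators of the hyperelliptic Torelli group found by T.~Brendle, D.~Margalit, and A.~Putman~\cite{BMP}. Our representations on twisted homology are of the kind considered by D.~Long~\cite{Lo}. We do not use the theorems of these papers.

\subsection{Contents of the paper}
In Section~\ref{S.systems}, we introduce the systems of equations and state the three steps of the reduction. The first step, from tilings to equations, is carried out in Section~\ref{S.tilings}. Section~\ref{S.zeros} contains the construction with two double zeros. It is applied in Sections~\ref{S.marking} and~\ref{S.curves} to the two remaining steps, and the principal results are deduced at the end of Section~\ref{S.curves}.

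\section{Peripheral systems}\label{S.systems}

In this section, we fix the terminology, split Theorem~\ref{th.tiles} into three propositions, and prove two lemmas on the monodromy of families of curves.

\subsection{Systems and solutions}
Unless stated otherwise, a variety is smooth, connected, quasi-projective, and defined over~$\Qbar$. An \emph{arc} in a variety~$X$ is a germ of a holomorphic map of a punctured disk to~$X$ given by algebraic functions. The image of a small counterclockwise circle defines a conjugacy class in $\pi_1(X)$, and its elements are called \emph{peripheral}. A peripheral element is always assumed to be given by an arc. Meridians of boundary divisors are peripheral, and so are positive powers of peripheral elements.

For an operator~$h$, let $N_m(h)=1+h+\dots+h^{m-1}$. If $N_m(h)=0$, then $h^m=1$ and $N_{km}(h)=0$ for all $k>0$. In characteristic~$p$, the relation $h^m=1$ implies $N_{pm}(h)=0$.

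\begin{definition}
A \emph{system}~$\cD$ consists of a variety~$X$, a finite list of \emph{relations} $(g,\epsilon,m)$, where $g\in\pi_1(X)$ is peripheral, $\epsilon=\pm1$, and $m\ge1$, and a computable function~$d$ assigning a positive integer to each arc in~$X$. A \emph{marked} system has, in addition, a distinguished pair $(g_0,m_0)$, with $g_0$ peripheral and $m_0\ge1$.

A \emph{solution modulo} a prime~$p$ is a representation~$\rho$ of $\pi_1(X)$ in a finite dimensional $\F_p$-vector space such that $N_m(\epsilon\rho(g))=0$ for each relation. A representation is \emph{bounded} if $\rho(\alpha)^{d(\alpha)}=1$ for each arc~$\alpha$.
\end{definition}

Thus, the relation $(g,-1,2)$ means $\rho(g)=1$. We identify representations with local systems.

\subsection{The reduction: the statements}

\begin{proposition}\label{p.tiles}
From a tile set~$T$, one can compute a marked system~$\cD$ and a prime $p>5$ with property $(-)$ below if $T$ has no periodic tiling, and with property $(+)$ if it has one.
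\begin{itemize}
\item[$(-)$] One has $N_{m_0}(\rho(g_0))=0$ for every solution~$\rho$ modulo~$p$.
\item[$(+)$] There is a bounded solution $\rho\colon\pi_1(X)\to\GL(V)$ modulo~$p$ with $\rho(g_0)^{m_0}=1$, and a linear form $\chi\colon\End V\to\F_p$ such that
\[
\chi\bigl(\rho(g)\,N_{m_0}(\rho(g_0))\,\rho(g')\bigr)\ne0\quad\text{for all $g,g'\in\pi_1(X)$.}
\]
\end{itemize}
\end{proposition}

\begin{proposition}\label{p.marking}
From a marked system~$\cD$ and a prime $p>5$, one can compute a system~$\cD'$ with the following properties. If $\cD$ satisfies~$(-)$, then $\cD'$ has no nonzero solution modulo~$5$. If $\cD$ satisfies~$(+)$, then $\cD'$ has a nonzero bounded solution modulo~$5$.
\end{proposition}

\begin{proposition}\label{p.curve}
From a system, one can compute an irreducible curve $B\subset\PP^2$ with the following properties. If the system has no nonzero solution modulo~$5$, then all finite quotients of $\pi_1(\PP^2\sm B)$ are cyclic. If it has a nonzero bounded solution modulo~$5$, then $\pi_1(\PP^2\sm B)$ has a non-solvable finite quotient.
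\end{proposition}

The constructions consist of resolution of singularities, semistable reduction of curves, linear algebra, computation of expansions of algebraic functions, and choices of general objects. Here, `general' is always a transversality or nonvanishing condition, which can be tested by elimination. All these operations are algorithmic over~$\Qbar$. What matters is that no choice depends on a solution, whose existence is unknown. The function~$d$ is included in the data for this reason.

We use the Zariski--Lefschetz theorem in the following forms; see~\cite{Z2}, \cite{GM}. A general two-dimensional linear section of a variety embedded in a projective space has the same fundamental group as the variety. The group of the complement of a reduced projective hypersurface is generated by the meridians in any line transversal to it.

\subsection{Monodromy with coefficients}

\begin{lemma}\label{l.twist}
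Let $F$ be an oriented surface with a local system~$\cL$, and let $\phi$ be a product of powers $\tau_i^{k_i}$, $k_i>0$, of Dehn twists supported in disjoint annuli. Let $h_i$ be the holonomy of~$\cL$ along the $i$-th annulus, and assume that $N_{k_i}(h_i)=0$ for all~$i$. Then $\phi$ has a lift to~$\cL$ which is identical outside the annuli. This lift acts identically on $H_1(F,F_0;\cL)$ for any finite set~$F_0$ disjoint from the annuli.
\end{lemma}

\begin{proof}
The lift exists since $h_i^{k_i}=1$. A segment crossing the $i$-th annulus with coefficient~$v$ is changed by the core circle with coefficient $\pm N_{k_i}(h_i)v=0$.
\end{proof}

\begin{lemma}\label{l.bound}
Let $\mathcal C\to Y$ be a smooth proper family of curves with an \'etale multisection removed, let $F_0\subset\mathcal C$ be another \'etale multisection, possibly empty, and let $\mathcal C\to X$ be a morphism. Given~$p$ and a computable function~$d$ on the arcs in~$X$, one can compute a function~$d'$ on the arcs in~$Y$ such that, for each $\F_p$-local system~$L$ on~$X$ bounded by~$d$, the local system $y\mapsto H_1(\mathcal C_y,F_{0,y};L)$ is bounded by~$d'$.
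\end{lemma}

\begin{proof}
Restrict the family to an arc. After a base change of computable degree~$e$, it has a regular semistable model in which the multisections are disjoint sections and the map extends to a morphism to a compactification of~$X$. A disk transversal to a component of the central fiber at a general point gives an arc~$c_i$ in~$X$. Let $n$ be a common multiple of all $d(c_i)$.

The vanishing cycle of a node is the ratio $c_ic_j^{-1}$ of two commuting meridians, so its holonomy has order dividing~$n$. The $np$-th power of the monodromy acts identically on~$L$ away from the vanishing annuli, and it is the $np$-th power of the twist in each annulus. By Lemma~\ref{l.twist}, we can take $d'=enp$.
\end{proof}

\section{Tilings}\label{S.tilings}

Here, we prove Proposition~\ref{p.tiles}. The tiles are placed at the points of a coset of $\Z[i]$, and the two shifts of a tiling are multiplications by Gaussian integers.

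\subsection{Adjusting the period}\label{s.period}
We may assume that, if $T$ has a periodic tiling, it has tilings of all sufficiently large periods. Indeed, replace $T$ with $T\times\{0,1\}^2$. Allow $(t',r',s')$ to the right of $(t,r,s)$ if $s'=s$ and either $r'=0$ and $t'$ may be placed to the right of~$t$, or $(r,r')=(0,1)$ and $t'=t$. Define the vertical rule symmetrically. The new tilings are obtained from the old ones by doubling some rows and columns. Thus, a new periodic tiling gives an old one, and an old tiling of period~$n$ gives new tilings of all periods $\ge n$.

\subsection{The arrangement}
Let $\cO=\Z[i]$ and $E=\C/\cO$, and let
\[
a=\tfrac13,\qquad \varphi_0=1,\qquad \varphi_1=4,\qquad \varphi_2=1+3i.
\]
Note that $\varphi_j(a+\cO)\subset a+\cO$. On $E^5$, with coordinates $(x,y,v_0,v_1,v_2)$, consider the eight irreducible divisors $D_e=\{\ell_e=0\}$, where $\ell_e$ runs over
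\[
x-a,\qquad y-a,\qquad v_j-\varphi_jx,\qquad v_j-y\qquad(j=0,1,2).
\]
We call the first two \emph{tile divisors} and the other six \emph{links}. Any three of the linear parts of the~$\ell_e$ are linearly independent. Let $X_0=E^5\sm\bigcup D_e$, let $\delta_e$ be a meridian of~$D_e$, and let $K_e\subset\pi_1(X_0)$ be its normal closure. The following lemma is analogous to the product theorem of M.~Oka and K.~Sakamoto~\cite{OS}.

\begin{lemma}\label{l.commute}
The subgroups $K_e$ and $K_{e'}$ commute whenever $e\ne e'$.
\end{lemma}

\begin{proof}
Pick an elliptic curve $E'\subset E^5$ parallel to~$D_e$ and to none of the other divisors, and let $q\colon E^5\to E^5/E'$ be the projection. The other seven divisors are \'etale over $E^5/E'$. By the independence above, their pairwise intersections do not meet the fiber over a general point of $q(D_e)$. Hence, over a small ball~$U$ about such a point, $X_0$ is topologically the product of $U\sm q(D_e)$ and a general fiber~$F$. It follows that $\delta_e$ commutes with the image of $\pi_1(F)$. This image is normal in $\pi_1(X_0)$ and contains a meridian of each $D_{e'}$, $e'\ne e$.
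\end{proof}

\subsection{The system}
Pick eight distinct odd primes $m_e\ge2|T|$, let $m$ be their product, and pick a prime $p\equiv1\bmod m$. The elements of $\Z/m_e$ are called the \emph{colors} of~$D_e$. For each tile divisor, fix a map $\Z/m_e\to T$ such that each tile is the image of two consecutive colors. The \emph{code} of a collection of colors $(c_e)_{e\in I}$ is $\sum c_em/m_e\in\Z/m$; for a given~$I$, it determines the collection.

Let $X=X_0\times\C^*$, and let $\kappa$ be the generator of $\pi_1(\C^*)$. For $j=0,1,2$, let $\tau_j$ be given by a general arc centered at a general point of the locus $x=y=v_j=a$. This locus lies in the two tile divisors and the two links involving~$v_j$, and $\tau_j$ is a product of meridians of these four divisors. A collection of their colors is \emph{forbidden} if both links have color~$1$ and the $y$-tile is not equal to (for $j=0$), not allowed to the right of (for $j=1$), or not allowed above (for $j=2$) the $x$-tile.

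The relations of~$\cD$ are
\begin{gather}
\delta_e^{m_e}=1,\qquad N_{m_e}(\kappa^{m/m_e})=0\qquad\text{for all $e$},\label{eq.orders}\\
N_m(\tau_j\kappa^{-c})=0\qquad\text{for each code $c$ forbidden for $j$}.\label{eq.forbid}
\end{gather}
Let $\tau$ be given by a general arc centered at the origin of~$E^5$; it is a product of meridians of the six links. Let $c_0$ be the code of the collection in which all six links have color~$1$. We mark the pair $(g_0,m_0)=(\tau\kappa^{-c_0},m)$ and let $d\equiv m$.

\subsection{Proof of Proposition~\ref{p.tiles}}
First, assume that $(-)$ fails; we construct a periodic tiling. By~\eqref{eq.orders} and Lemma~\ref{l.commute}, one has $g_0^m=1$ in any solution. Hence, $g_0$ has eigenvalue~$1$ in some solution. Extending the scalars to $\bar\F_p$ and passing to a composition factor, we may assume that this solution is irreducible. Then $\kappa$ acts as a primitive $m$-th root of unity~$\zeta$.

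The kernel~$K$ of $\pi_1(X_0)\to\cO^5$ is the fundamental group of the complement in~$\C^5$ of the hyperplanes $\ell_e=\xi$, $\xi\in\cO$. It is generated by the subgroups~$K_e$. By Clifford's theorem, the solution is a semisimple $K$-module. Pick a simple summand~$W$ in which $\tau$ has eigenvalue~$\zeta^{c_0}$. By Lemma~\ref{l.commute}, one has $W=\bigotimes W_e$, where $K_e$ acts on the factor~$W_e$ only.

Let $C_e(\xi)$ be the set of colors~$c$ such that $\zeta^{cm/m_e}$ is an eigenvalue in~$W$ of a meridian of the hyperplane $\ell_e=\xi$. This set is nonempty, and it is well defined because all such meridians are conjugate in~$K$. It is periodic in~$\xi$, since a finite index subgroup of $\pi_1(X_0)$ preserves the isomorphism class of~$W$. We may assume that $\tau$ is a loop near the origin of~$\C^5$; then $1\in C_e(0)$ for all six links. Choosing the smallest color in each set, we obtain from the tile divisors two periodic functions $t_x,t_y\colon a+\cO\to T$.

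Let $\xi\in a+\cO$ and $j\in\{0,1,2\}$. The four hyperplanes
\[
x=\xi,\qquad y=\varphi_j\xi,\qquad v_j=\varphi_jx,\qquad v_j=y
\]
meet over the center of~$\tau_j$. Hence, a conjugate of~$\tau_j$ is a product of their meridians. These act on four different tensor factors, so all products of their eigenvalues occur. By~\eqref{eq.forbid}, the chosen colors are not forbidden. For $j=0$, this gives $t_x=t_y$. For $j=1,2$, it shows that
\[
(r,s)\mapsto t_x(\varphi_1^r\varphi_2^sa),\qquad r,s\ge0,
\]
is a tiling of a quadrant. The powers of~$\varphi_j$ are eventually periodic modulo any integer. Hence, this tiling is doubly periodic for $r,s\gg0$, and $T$ has a periodic tiling.

Now, assume that $T$ has a periodic tiling. By~\ref{s.period}, it has one of period~$3^\nu$ with $9^\nu\ge m$. Let $E_\nu=\C/3^\nu\cO$ and $\Omega=\cO/3^\nu\cO$. The $3$-adic logarithm shows that $\varphi_1,\varphi_2$ form a basis of
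\[
(1+3\cO)/(1+3^{\nu+1}\cO)\cong(\Z/3^\nu)^2.
\]
This group acts simply transitively on $a+\Omega\subset E_\nu$. Thus, the tiling is a function $t\colon a+\Omega\to T$ such that $t(\varphi_1\xi)$ is allowed to the right of $t(\xi)$ and $t(\varphi_2\xi)$ above it.

For each tile divisor, lift $t$ to a coloring of $a+\Omega$ whose colors sum to zero. This is possible since there are two consecutive choices at each of the $9^\nu$ points. For each link, give $0\in\Omega$ the color~$1$, give $1\in\Omega$ the color~$-1$, and give the other points the color~$0$. Fix $\zeta\in\F_p^*$ of order~$m$. For each~$e$, there is a rank one local system on~$E_\nu$ minus the colored points, with holonomy in $\langle\zeta\rangle$, which equals $\zeta^{cm/m_e}$ about each point of color~$c$. Pull these systems back to~$E_\nu^5$ by the linear parts of the~$\ell_e$, take their tensor product, and push it forward to~$X_0$. Letting $\kappa$ act as~$\zeta$, we obtain a representation~$\rho$. Its space~$V$ is a sum of lines indexed by~$\Omega^5$, which are permuted by translations.

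Each arc lifts to~$E_\nu^5$, so it acts diagonally by $m$-th roots of unity. In particular, $\rho$ is bounded. Relations~\eqref{eq.orders} are clear. Relations~\eqref{eq.forbid} hold since the two links involving~$v_j$ have color~$1$ only at points with $y=\varphi_jx$ in~$E_\nu$.

Finally, $N_m(\rho(g_0))$ is $m$ times the coordinate projection corresponding to the \emph{subgroup} $\Omega_0\subset\Omega^5$ defined by the six links. Hence, the nonzero rows of a matrix $\rho(g)N_m(\rho(g_0))\rho(g')$ form one coset of~$\Omega_0$, and each of them has exactly one nonzero entry. Select one row in each coset, and let $\chi$ be the sum of all entries in the selected rows. This proves~$(+)$. \qed

\section{Functions with two double zeros}\label{S.zeros}

Throughout this section, we fix an odd prime~$p$ and a system~$\cD$, marked or not. We construct a group whose finite quotients contain solutions of~$\cD$ modulo~$p$.

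\subsection{The pencil}\label{s.pencil}
Replace $X$ with $X\times\C^2$ and the $i$-th arc $\alpha(t)$ in the list of relations and marking with $(\alpha(t),i+t,1/t)$. In a smooth compactification, the new arcs are smooth branches centered at distinct boundary points. Blowing up the centers repeatedly, we make each of them a meridian of a boundary divisor of its own. Pass to a general surface section~$\bar S$ and add a general curve to its boundary, so that the boundary becomes a reduced very ample divisor~$Z$. Let $S=\bar S\sm Z$, and add to~$\cD$ the relation $(g,-1,2)$ for the meridian~$g$ of the new curve. The solutions of~$\cD$ are now the representations of $\pi_1(S)$ satisfying the relations.

Write $Z=Z'+Z_0$, where $Z_0$ is the component with meridian~$g_0$, or $Z_0=0$ if $\cD$ is not marked. Sections of the multiples of~$Z$ are also regarded as regular functions on~$S$. Fix $k>0$ so large that $2kZ-Z'$ separates all subschemes of length~$\le10$, and pick a general section $b_0\in H^0(2kZ)$. Let $\cV\subset H^0(2kZ)$ be the space of sections whose restriction to~$Z'$ is a multiple of that of~$b_0$, and let $\cB\subset\cV$ be the affine hyperplane where the two restrictions are equal.

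Next, pick a general $f\in H^0((2k+1)Z)$. The curves $\Sigma_c=\{f=c\}\subset S$ are connected. Their closures meet $Z$ transversally at the same smooth points, called the \emph{punctures}, and $b_0$ does not vanish at these points. Finitely many curves~$\Sigma_c$ are singular, each with a single node. Let $\Sigma$ denote a nonsingular one, $\bar\Sigma$ its closure, and $\pi=\pi_1(\Sigma)$. Since $f\colon S\to\C$ is a Lefschetz fibration which is trivial at infinity, $\pi_1(S)$ is the quotient of~$\pi$ by the vanishing cycles.

Finally, fix an integer $n>0$ divisible by $2p\,d(g)$ for the meridians~$g$ of all components of~$Z$.

\subsection{The variety $Y$}\label{s.Y}
Let $\bar C$ be the variety of pairs $(x_1,x_2)$ of points lying in the same nonsingular curve $\Sigma=\Sigma_c$, and let $C\subset\bar C$ be the complement of the diagonal. Let $\bar Y\to\bar C$ be the affine bundle of the functions $b\in\cB$ whose restriction to~$\Sigma$ vanishes on the divisor $2x_1+2x_2$. Define the open subset $Y\subset\bar Y$ by the following conditions: $x_1\ne x_2$, these two zeros are exactly double, and all other zeros of the section~$b$ on~$\bar\Sigma$ are simple and distinct from the punctures.

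On~$Y$, the square root $\sqrt b$ has two holomorphic branches near~$x_i$. Their monodromy is a character $\sg_i\colon\pi_1(Y)\to\{\pm1\}$. Let $\sg=\sg_1\sg_2$.

Recall that the group of the complement of three lines through the origin of~$\C^2$ is generated by three meridians, and that their product is central and is represented by a general arc. Consider a general point of~$\bar Y$ at which $x_1=x_2$ is a zero of order five. Near this point, $\bar Y\sm Y$ is transversally such a triple of lines: the points $x_1,x_2$ may collide, or a simple zero may run into $x_1$ or~$x_2$. Denote the respective meridians by $\lambda,h_1,h_2$, so that $\theta=\lambda h_1h_2$ commutes with all three.

\subsection{Local models}\label{s.models}
A \emph{model} is a map to~$Y$ of the complement of the lines $u_1u_2(u_1-u_2)=0$ in a small bidisk, under which $x_i$ is the point with a certain local coordinate $u=u_i$. In each model, we prescribe the zeros of a section near one point. The section is chosen to be algebraic and holomorphic on the whole bidisk, and otherwise general at its center. This is possible by the choice of~$k$.

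\smallskip
(a) \emph{The model of a relation} $(g,\epsilon,m)$. Fix~$\Sigma$, a puncture~$s$ with meridian~$g$, and a coordinate~$u$ on~$\bar\Sigma$ centered at~$s$. Let $j=1$ if $\epsilon=-1$, and $j=2$ if $\epsilon=1$. Choose $\tilde b\in\cV$ whose divisor near~$s$ is that of
\[
(u-u_1)^2(u-u_2)^2\bigl(u^j-(u_1u_2)^{n-2}\bigr).
\]
One has $\tilde b=\delta b_0$ on~$Z'$, and evaluation at~$s$ shows that $\delta$ is $(u_1u_2)^n$ times a unit. Let $b=\tilde b/\delta$. Near each of the other punctures on~$Z'$, this function has one simple zero, whose coordinate is $\delta$ times a unit.

\smallskip
(b) \emph{The model of a node}. Choose coordinates at the node of a singular curve~$\Sigma_c$ so that $f=c+uv$. Let $\Sigma$ be the curve $uv=(u_1u_2)^{2n}$, and choose $b\in\cB$ whose divisor near the node is that of
\[
u^{-1}(u-u_1)^2(u-u_2)^2\bigl(u^2-(u_1u_2)^{2n-2}\bigr).
\]
The polar part of this expression equals~$-v$. Hence, it is a polynomial in $u,v,u_1,u_2$, equal to $u^5-v$ at the center, and its zeros form a flat family of length six. We attach to this model the triple $(g,\epsilon,m)=(\gamma,-1,2)$, where $\gamma$ is the vanishing cycle.

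\smallskip
(c) \emph{The model of the marking}. Fix~$\Sigma$, a puncture $s_0\in Z_0$, and a coordinate~$u$ centered at~$s_0$. Choose $b\in\cB$ whose divisor near~$s_0$, as that of a section, is given by $(u-u_1)^2(u-u_2)^2$. We attach to this model the triple $(g,\epsilon,m)=(g_0,1,m_0)$.

\smallskip
In each model, let $\alpha_1,\alpha_2$ be the meridians of the lines $u_1=0$ and $u_2=0$. The meridian of the line $u_1=u_2$ is conjugate to~$\lambda$ and is denoted by the same letter. Choose them so that $\alpha_0=\lambda\alpha_1\alpha_2$ is central. The formulas above show that
\begin{equation}\label{eq.sign}
\sg(\alpha_1)=\epsilon.
\end{equation}
Furthermore, modulo $\alpha_1^m$ and $\alpha_2^m$, one has
\begin{equation}\label{eq.norm}
\alpha_0^m=(\alpha_0\alpha_2^{-1})^m=(\lambda\alpha_1)^m=\prod_{i=0}^{m-1}\alpha_1^i\lambda\alpha_1^{-i}.
\end{equation}

\begin{definition}
Let $\cR$ be the following finite set of peripheral elements:
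\begin{itemize}
\item[--] $\lambda^p$, $h_1^2$, $h_2^2$, and $\theta^2$;
\item[--] $\alpha_0^m$, $\alpha_1^m$, and $\alpha_2^m$ for each model (a) or~(b);
\item[--] $\alpha_1^{m_0}$ and $\alpha_2^{m_0}$ for model~(c), if $\cD$ is marked.
\end{itemize}
Let $G$ be the quotient of $\pi_1(Y)$ by~$\cR$, and let $A\subset G$ be the normal closure of~$\lambda$. If $\cD$ is marked, let $z$ be the element $\alpha_0^{m_0}$ of model~(c).
\end{definition}

\subsection{The monodromy}
Given a local system~$L$ on~$S$, denote by $\cL=L\otimes\sqrt b$ its twist by the sign system of~$\sqrt b$. It is defined on the complement in~$\Sigma$ of the simple zeros of~$b$.

\begin{lemma}\label{l.monodromy}
Let $L$ be a bounded solution modulo~$p$, and let $\mu\in\cR$ be an element not coming from model~{\rm(c)}. Then the monodromy along~$\mu$ of the curve~$\Sigma$, with all zeros marked and with coefficients~$\cL$, is as in Lemma~\ref{l.twist}. Besides, $\mu$ acts identically on $H_1(\Sigma;L)$.
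\end{lemma}

\begin{proof}
The element $\lambda^p$ gives the $p$-th power of a twist with holonomy~$1$. The elements $h_i^2$ and~$\theta^2$ give squares of twists about circles enclosing one simple zero, and their holonomy is~$-1$.

In models (a) and~(b), the prescribed zeros fall into groups of comparable modulus. Along~$\alpha_i$, each group makes an integral number of turns, the inner groups making more. Hence, the monodromy consists of twists about circles $|u|=\mathrm{const}$. In model~(a), these circles enclose the $j$ innermost zeros. In both models, the holonomy of~$\cL$ along them is $\epsilon g$. The exponents for $\alpha_i^m$ are multiples of~$m$, and $N_m(\epsilon g)=0$ on~$L$.

In model~(a), there are also twists about each of the other punctures on~$Z'$ together with the nearby zero. Their exponents are multiples of~$n$, and the order of their holonomy divides $n/p$ since $L$ is bounded.

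Away from the node and the punctures, the family of curves in~$S$ extends over the whole bidisk. So does the sign system, as $\delta$ is a square. Hence, the parallel transport is identical there, and it is the lift described in Lemma~\ref{l.twist}.

For the last statement, the curve~$\Sigma$ degenerates only in model~(b). In this case, its monodromy is a power of the twist about~$\gamma$ with an exponent divisible by~$p$.
\end{proof}

\subsection{The module}

\begin{proposition}\label{p.module}
The group~$A$ is abelian and annihilated by~$p$. Its image in any finite quotient of~$G$ has the structure of a solution of~$\cD$ modulo~$p$. If $\cD$ is marked, the image of~$z$ belongs to the image of the operator $N_{m_0}(g_0)$, for an appropriate conjugate of~$g_0$.
\end{proposition}

\begin{proof}
\emph{Step~1: commutativity.} In~$G$, one has $\lambda=\theta h_2h_1$, where $h_1$, $h_2$, $\theta$ have order at most two and $\theta$ commutes with~$h_i$. Hence,
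\begin{equation}\label{eq.invert}
h_i\lambda h_i^{-1}=\lambda^{-1},\qquad i=1,2.
\end{equation}

Let $\Phi$ be the kernel of the epimorphism $\pi_1(Y)\to\pi_1(C)$. It is the image of the group of a general fiber; see~\cite[Lemma~1.5]{No}. The fiber of~$\bar Y$ over $(x_1,x_2)$ is an affine chart in the projective space of the sections in~$\cV$ vanishing on $2x_1+2x_2$. After this divisor is subtracted, these sections define a birational immersion of~$\bar\Sigma$. The fiber of~$Y$ is the complement of the following hypersurfaces: the dual variety of~$\bar\Sigma$, the hyperplane at infinity, the hyperplanes of the divisors containing a puncture on~$Z_0$, and the hyperplanes $H_1,H_2$ of the divisors containing $x_1$ or~$x_2$. They form flat families over~$\bar C$. They are reduced and pairwise distinct in every fiber, except that $H_1=H_2$ over the diagonal.

Take a general line in the fiber over a general point of the diagonal, and deform it over a small general disk transversal to the diagonal. The deformed lines are transversal to all the hypersurfaces, so they carry generators of~$\Phi$. At the center of the disk, the points of intersection with $H_1$ and~$H_2$ collide as in~\ref{s.Y}, and all other points stay apart. Hence, $\Phi$ is generated by $h_1$, $h_2$, and meridians that commute with~$\lambda$. The character $\sg$ equals~$-1$ on $h_1,h_2$ and equals~$1$ on the other generators. By~\eqref{eq.invert}, each $\phi\in\Phi$ conjugates $\lambda\in G$ to $\lambda^{\sg\phi}$. As $\Phi$ is normal, the same holds for every conjugate of~$\lambda$.

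By~\eqref{eq.invert} again, $\lambda^2$ lies in the image of~$\Phi$. Since $\lambda^p=1$ and $p$ is odd, so does~$\lambda$, and hence so do all its conjugates. They have odd order, so they cannot act by a nontrivial inversion. Thus, they commute with each other.

\emph{Step~2: the action.} Write $A$ additively, and let $g\in\pi_1(Y)$ act on it by conjugation multiplied by $\sg g$. Both $\Phi$ and~$\lambda$ act trivially, so the action factors through $\pi_1(\bar C)$. It also descends to the image of~$A$ in any quotient of~$G$.

The group of the diagonal of~$\bar C$ fixes~$\lambda$. Indeed, its loops lift to the boundary of a tubular neighborhood of the divisor $x_1=x_2$ in~$\bar Y$, away from the other components of $\bar Y\sm Y$. Such lifts commute with~$\lambda$, and $\sg_1=\sg_2$ on them.

The group $\pi_1(\bar C)$ contains the commuting normal subgroups $\pi\times1$ and $1\times\pi$, and it is the product of $1\times\pi$ and the group of the diagonal. Therefore, $A$ is spanned by the orbit $(1\times\pi)\lambda$. Regard $A$ as a $\pi$-module via $\pi\times1$. We conclude that \emph{an element of $\Z[\pi]$ annihilating~$\lambda$ annihilates the whole of~$A$}. This holds for any choice of the base point on the diagonal.

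\emph{Step~3: the relations.} Consider a model with triple $(g,\epsilon,m)$, and put the base point in it. In models (a) and~(c), the image of~$\alpha_1$ in $\pi_1(\bar C)$ is $(g,1)$. In model~(b), it is the product of $(g,1)$ and a loop along which $f$ goes around the critical value while the coordinates $u_1=u_2$ are fixed. This last loop commutes with $(g,1)$ and lies in the diagonal, so it fixes~$\lambda$. In all cases, \eqref{eq.sign} and~\eqref{eq.norm} give
\[
\alpha_0^m=N_m(\epsilon g)\lambda\in A.
\]
In models (a) and~(b), the left hand side is trivial. By Step~2, $N_m(\epsilon g)$ annihilates~$A$. Models~(b) thus show that the vanishing cycles act trivially, so that $A$ is a $\pi_1(S)$-module. Models~(a) give the relations of~$\cD$, and model~(c) gives the statement about~$z$.
\end{proof}

\section{Removing the marking}\label{S.marking}

In this section, $\cD$ is a marked system, and we keep the notation of Section~\ref{S.zeros}. The main task is to show that, under condition~$(+)$, the element~$z$ acts without fixed vectors in some representation of~$G$.

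\subsection{A representation of~$G$}\label{s.W}
Let $L$ be the bounded solution~$\rho$ given by~$(+)$. For a point of~$Y$, let $\Sigma^\circ$ be the complement in~$\Sigma$ of the simple zeros of~$b$. Define $W$ as the quotient of
\[
H_1(\Sigma^\circ\sm x_1,\,x_2;\,\cL)
\]
by the classes supported on a small circle about the puncture~$s_0$. These spaces form a local system on~$Y$.

\begin{lemma}\label{l.W}
All elements of~$\cR$ act identically on~$W$.
\end{lemma}

\begin{proof}
By Lemmas \ref{l.monodromy} and~\ref{l.twist}, only model~(c) needs to be considered. The element $\alpha_i^{m_0}$ acts as the $m_0$-th power of the twist about a circle~$\gamma_i$ enclosing $s_0$ and~$x_i$. Since $\rho(g_0)^{m_0}=1$, it changes a relative cycle by the circle~$\gamma_i$ with coefficient $N_{m_0}(g_0)v$, where $v$ is the total coefficient with which the cycle crosses~$\gamma_i$.

For $i=1$, the cycle has no boundary inside~$\gamma_1$, and the holonomy there is generated by~$g_0$. Hence, $v$ is in the image of $g_0-1$, and $N_{m_0}(g_0)v=0$. For $i=2$, the circle~$\gamma_2$ is homotopic in $\Sigma^\circ\sm x_1$ to a small circle about~$s_0$, so its class in~$W$ vanishes.
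\end{proof}

A small circle about~$x_1$ defines a map $\iota\colon\cL_{x_1}\to W$, and the boundary defines a map $\partial\colon W\to\cL_{x_2}$, with $\partial\iota=0$. The map~$\iota$ is injective, as one sees by intersecting with a path from~$x_1$ to a simple zero. The map~$\partial$ is onto: a loop at~$x_2$ about a simple zero, taken with coefficient~$v$, has boundary~$-2v$. Hence, $\phi\mapsto1+\iota\phi\partial$ identifies the additive group
\[
H=\Hom(\cL_{x_2},\cL_{x_1})\cong\End V
\]
with a subgroup of $\GL(W)$. The monodromy normalizes~$H$ and acts on it by transformations of the form $\phi\mapsto\pm\rho(g)\phi\rho(g')$.

The element~$\lambda$ is the twist about a circle enclosing $x_1$ and~$x_2$, so it acts as $\pm\mathrm{id}\in H$. By~\eqref{eq.norm} and Lemma~\ref{l.W}, the element~$z$ acts as $\pm N_{m_0}(\rho(g_0))\in H$. Let $\bar G\subset\GL(W)$ be the finite group generated by~$H$ and the monodromy. By~$(+)$,
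\begin{equation}\label{eq.chi}
\text{$\chi$ vanishes on no conjugate of~$z$ in~$\bar G$.}
\end{equation}

\subsection{Proof of Proposition~\ref{p.marking}}
Let $\cD'$ be the system on~$Y$ with the relations
\[
\mu=1\quad(\mu\in\cR),\qquad N_p(z)=0.
\]
The local system~$W$ is a subquotient of the relative homology, with coefficients~$L$, of the double covering of $\Sigma^\circ\sm x_1$ defined by~$\sqrt b$. Equip $\cD'$ with the function~$d'$ given by Lemma~\ref{l.bound} for this family of double coverings. It does not depend on~$L$.

Assume~$(-)$. A solution of~$\cD'$ modulo~$5$ factors through a finite quotient of~$G$, and $z=1$ in this quotient by Proposition~\ref{p.module}. Then $N_p(z)=p$ is invertible modulo~$5$, so the solution is zero.

Assume~$(+)$. Let $\xi$ be a primitive $p$-th root of unity over~$\F_5$, let $\phi\in H$ act on $\F_5(\xi)$ as $\xi^{\chi(\phi)}$, and induce this representation to~$\bar G$. By~\eqref{eq.chi}, the element~$z$ acts diagonally by primitive $p$-th roots of unity, so $N_p(z)=0$. The resulting representation of $\pi_1(Y)$ factors through the monodromy of~$W$. Hence, it is trivial on~$\cR$ and bounded by~$d'$. \qed

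\section{Plane curves}\label{S.curves}

Here, we prove Proposition~\ref{p.curve} and deduce the principal results. We apply Section~\ref{S.zeros} to an unmarked system, with $p=5$. Thus, $Z'=Z$.

\subsection{An irreducible discriminant}\label{s.discr}
Let $U_0$ be the variety of pairs $(c,b)\in\C\times\cB$ such that $\Sigma_c$ is nonsingular and $b$ has only simple zeros on it. The complement of~$U_0$ is reducible: it has one component for each critical value of~$f$, and one more for multiple zeros. We merge these components by enlarging the family.

For a point $(a_0,a_1,b)$ of the affine space $H^0(kZ)\times H^0(kZ)\times\cB\cong\C^N$, consider the curve $\Gamma\subset S\times\C$ given by
\[
F_1:=f+a_0+a_1w=0,\qquad F_2:=w^2-b=0.
\]
The terms $a_0$ and $a_1w$ have smaller pole order than~$f$. Hence, the closure of~$\Gamma$ in the total space of the line bundle~$kZ$ meets the preimage of~$Z$ transversally at a fixed set of points. Let $\Delta\subset\C^N$ be the closed set of the parameters for which $\Gamma$ is singular, and let $U=\C^N\sm\Delta$. Setting $a_0=-c$ and $a_1=0$ embeds $U_0$ into~$U$. Let $\sigma\in\pi_1(U_0)$ be the half twist of two colliding zeros.

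\begin{lemma}\label{l.irreducible}
The set~$\Delta$ is an irreducible hypersurface, and $\sigma$ is its meridian.
\end{lemma}

\begin{proof}
The set~$\Delta$ is the projection of the locus $I\subset S\times\C\times\C^N$ given by $F_1=F_2=0$ and $dF_1\wedge dF_2=0$. The last condition says that a $2\times3$ matrix has rank at most one, so each component of~$I$ has dimension at least $N-1$. The part of~$I$ where $dF_2=0$ has dimension $N-2$. The rest is an affine bundle over the irreducible variety of the triples $(x,w,b)$ with $F_2=0$ and $dF_2\ne0$, since the $1$-jet of~$F_1$ at a point can be prescribed arbitrarily. Thus, $I$ is irreducible.

If $b$ has one double zero on a nonsingular curve~$\Sigma_c$ and its other zeros are simple, then $\Gamma$ has a single node, which is smoothed to first order by varying~$b$. At such a point, $\Delta$ is a smooth hypersurface with meridian~$\sigma$.
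\end{proof}

\subsection{The group $Q$}
Near a pair $(c,b)$ with two double zeros, the complement of~$U_0$ is a normal crossing. Hence, there is a principal $(S^1\times S^1)$-bundle $\tilde Y\to Y$ and a map $\tilde Y\to U_0$ splitting the two double zeros. The kernel of $\pi_1(\tilde Y)\to\pi_1(Y)$ is generated by two central elements $\sigma',\sigma''$, which map to conjugates of~$\sigma$.

For $\mu\in\cR$, let $\tilde\mu\in\pi_1(\tilde Y)$ be the lift whose geometric monodromy is the product of twists found in Lemma~\ref{l.monodromy}, with each point~$x_i$ replaced by a small disk containing two zeros. This lift does not depend on a solution.

A peripheral element is obtained from~$\tilde\mu$ as follows. Along the arc of~$\mu$, with parameter~$t$, add to~$b$ the term $t^{k_1}b_1+t^{k_2}b_2$, where $b_i\in H^0((2k-1)Z)$ is nonzero at~$x_i$ and vanishes doubly at the other point. For all large $k_1,k_2$, this gives an arc in~$U_0$ representing a lift of~$\mu$. Increasing $k_1$ or~$k_2$ by one multiplies this lift by $\sigma'$ or~$\sigma''$. Hence, $\tilde\mu(\sigma'\sigma'')^{5l}$ is peripheral for $l\gg0$.

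Further, a neighborhood of a pair $(c,b)$ with one zero of order five gives a homomorphism of the braid group $\mathbb B_5=\langle\sigma_1,\dots,\sigma_4\rangle$ to $\pi_1(U_0)$. Let $T_r\in\mathbb B_5$ be the full twist of the first $r$ strands. We define $Q$ as the quotient of $\pi_1(U)$ by the finitely many peripheral elements
\begin{equation}\label{eq.relators}
\sigma^5,\qquad T_3^2,\qquad T_4^5,\qquad T_5^2,\qquad\tilde\mu(\sigma'\sigma'')^{5l}\quad(\mu\in\cR).
\end{equation}

\begin{lemma}\label{l.positive}
If $L$ is a nonzero bounded solution modulo~$5$, then the monodromy of the local system $H_1(\Gamma;L)$ on~$U$ factors through~$Q$ and has non-solvable image.
\end{lemma}

\begin{proof}
Over~$U_0$, the curve~$\Gamma$ is the double covering of~$\Sigma$ ramified at the set~$P$ of zeros of~$b$, and
\[
H_1(\Gamma;L)=H_1(\Sigma;L)\oplus H_1(\Sigma\sm P;\cL).
\]
The element~$\sigma$ is a Dehn twist of~$\Gamma$ with trivial holonomy, so $\sigma^5$ acts identically. The braids $T_3^2$, $T_4^5$, $T_5^2$ act identically on the first summand, and Lemma~\ref{l.twist} applies to the second one. The elements~$\tilde\mu$ act identically on both summands by Lemma~\ref{l.monodromy}.

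The vanishing cycles of $\sigma_1$ and~$\sigma_2$, taken with the same nonzero coefficient, are independent since they meet once. The elements $\sigma_1,\sigma_2$ act on their span as the standard generators of $\SL(2,\F_5)$.
\end{proof}

\begin{lemma}\label{l.negative}
If the system has no nonzero solution modulo~$5$, then $Q$ has no nontrivial finite quotient.
\end{lemma}

\begin{proof}
We compute in a finite quotient of~$Q$. The image of $\pi_1(\tilde Y)$ modulo $\sigma',\sigma''$ is a finite quotient of~$G$, and $\lambda$ vanishes in it by Proposition~\ref{p.module}. In terms of~$\mathbb B_5$, with $\sigma'=\sigma_1$ and $\sigma''=\sigma_3$, this means that
\[
\Lambda:=T_4\sigma_1^{-2}\sigma_3^{-2}\in\langle\sigma_1,\sigma_3\rangle.
\]
The lantern relation gives $\Lambda hh'=T_5$, where $h,h'$ are the twists about the fifth strand together with one of the two pairs. They are conjugate to~$T_3$ and commute with $\sigma_1,\sigma_3$. As in~\eqref{eq.invert}, the element~$h$ inverts~$\Lambda$. It also commutes with~$\Lambda$, and $\Lambda^5=1$. Hence, $\Lambda=1$.

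Thus, $(\sigma_1\sigma_3)^2=T_4$ commutes with~$\sigma_2$, and so does $\sigma_1\sigma_3$, whose order divides~$5$. It follows that
\[
\sigma_1^{-1}\sigma_2\sigma_1=\sigma_3\sigma_2\sigma_3^{-1}=\sigma_2^{-1}\sigma_3\sigma_2.
\]
Hence, $\sigma_3\in\langle\sigma_1,\sigma_2\rangle$ commutes with~$\sigma_4$, and the braid relations give $\sigma_4=\sigma_3=\sigma_2=\sigma_1$. Then $\sigma_1^{12}=T_3^2=1$ and $\sigma_1^5=1$, so $\sigma_1=1$. By Lemma~\ref{l.irreducible}, the conjugates of~$\sigma_1$ generate~$Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.curve}}
It remains to impose the relations~\eqref{eq.relators}, up to the center, without adding components to the hypersurface, and then to fill in the hyperplane at infinity.

Let $\mu_1(t),\dots,\mu_r(t)$ be arcs in $U\subset\C^N$ representing the elements~\eqref{eq.relators}. Choose $M$ so large that changing an arc by terms of order $\ge M$ does not change the leading term of the equation of~$\Delta$ along it. Such a change preserves the class of the arc, by a linear homotopy. Let $q(s)=\prod_j(s-j)^M$, and let $\beta(s)$ be a rational vector function, with no finite poles other than $s=1,\dots,r$, such that $\beta(j+t)=\mu_j(t)\bmod t^M$. Consider the map
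\[
\Psi\colon(\C\sm\{1,\dots,r\})\times\C^N\to\C^N,\qquad\Psi(s,x)=\beta(s)+q(s)x,
\]
and let $\Delta_1\subset\C^{N+1}$ be the closure of $\Psi^{-1}(\Delta)$. Since $(s,\Psi)$ is an automorphism of the source, $\Delta_1$ is irreducible, and
\[
\Psi^{-1}(U)\cong(\C\sm\{1,\dots,r\})\times U.
\]
The meridian of the hyperplane $s=j$ is $(\nu_j,\mu_j)$, where $\nu_1,\dots,\nu_r$ are free generators of the group of the first factor. Filling in these hyperplanes, we see that $\tilde Q:=\pi_1(\C^{N+1}\sm\Delta_1)$ is the quotient of $\pi_1(U)$ in which all~$\mu_j$ are made central. Thus, $\tilde Q$ is a central extension of~$Q$, and the map $\tilde Q\to Q$ is induced by~$\Psi$.

Let $\omega\in\tilde Q$ be the loop about infinity in a general line. Its image under~$\Psi$ is an arc in~$U$. By Lemma~\ref{l.bound}, one can compute $e\ge2$ such that $\omega^e$ acts identically on $H_1(\Gamma;L)$ for each bounded solution~$L$. Let $\Delta_2$ be the preimage of~$\Delta_1$ under the map
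\[
\C^{N+1}\times\C^{N+1}\to\C^{N+1},\qquad(x,y)\mapsto x+(y_0^e,\dots,y_N^e).
\]
This map is a trivial bundle with fiber $\C^{N+1}$. Hence, $\Delta_2$ is irreducible, and its complement has group~$\tilde Q$. A general line is mapped to a curve of degree~$e$ with a general leading coefficient, so the meridian of the hyperplane at infinity is~$\omega^e$.

Let $B$ be a general plane section of the projective closure of~$\Delta_2$. It is irreducible, and $\pi_1(\PP^2\sm B)$ is the quotient of~$\tilde Q$ by~$\omega^e$. If the system has a nonzero bounded solution, this group has a non-solvable finite quotient by Lemma~\ref{l.positive}. If the system has no nonzero solution, Lemma~\ref{l.negative} shows that each finite quotient is generated by central elements. Such a quotient is abelian, and hence cyclic, as $B$ is irreducible. \qed

\subsection{Proof of Theorem~\ref{th.tiles} and the corollaries}\label{s.proof}
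Theorem~\ref{th.tiles} is obtained by applying Propositions \ref{p.tiles}, \ref{p.marking}, and~\ref{p.curve} in turn.

A presentation of $\pi_1(\PP^2\sm B)$ can be computed from the equation of~$B$, and so can all quotients of a given order. If Corollary~\ref{cor.bound} failed for some~$\psi$, listing the quotients of order at most $\psi(\deg B)$ would contradict Theorem~\ref{th.main}.

An algebraic function is expressible in radicals if and only if its monodromy group is solvable. A finitely generated linear group is residually finite by Malcev's theorem, so it is abelian if all its finite quotients are. Hence, either question in Corollary~\ref{cor.other}, asked about~$B_T$, decides whether $T$ has a periodic tiling. \qed

\end{document}
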